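\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\av}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{Tur\'an's conjecture and the reach of the flag algebra method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hatami and Norine constructed true inequalities between subgraph densities that have no proof by sums of squares. We ask which of the actual problems of extremal combinatorics have such proofs.

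We show that Tur\'an's conjecture on the density of $K_t^3$-free $3$-graphs has none, for every $t\ge4$. In particular, no level of the flag algebra hierarchy gives the bound $5/9$ for the tetrahedron. The conjecture cannot be derived in Razborov's Cauchy--Schwarz calculus either, even under the assumption that the hypergraph is regular.

In the other direction we prove a completeness theorem. Suppose that an inequality between hypergraph densities is robustly stable with respect to the blow-ups of a finite pattern, and that it has finitely many optimal weightings, all positive. Then it is a sum of squares if and only if its restriction to these blow-ups, which is an ordinary polynomial, has a sum of squares representation on the simplex. This condition is automatic when the optimal weightings are non-degenerate or the pattern has at most three parts. For example, the Tur\'an density of the Fano plane has an exact flag algebra proof.
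\end{abstract}

\maketitle

\noindent{\sc Keywords:} flag algebra, Tur\'an's conjecture, sum of squares, stability, supersaturation

\section{Introduction}

Razborov's flag algebras \cite{Raz07} attach to an extremal problem a hierarchy of semidefinite programs, whose values converge to the true answer (see also \cite{LS}). In the successful applications of the method some finite level is exact, and the result is a proof by sums of squares. Hatami and Norine \cite{HN} showed that such a proof need not exist, and that the validity of density inequalities is undecidable. Blekherman, Raymond, Singh and Thomas \cite{BRST} found small graph inequalities that are not sums of squares. Li and Liu \cite{LL} recently established undecidability and incompleteness for the Tur\'an densities of specially constructed finite families. Two basic questions remain. Can the method solve the problem for which it is best known? And is there a general reason why it is so often exact? We answer both.

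The problem in question is Tur\'an's \cite{Tur}. He conjectured that the maximum density of a $3$-graph with no complete subgraph $K_t^3$ on $t$ vertices is asymptotically $1-4/(t-1)^2$. For the tetrahedron this is $5/9$. Razborov \cite{Raz10} used flag algebras to obtain the upper bound $0.561666$, and to prove the conjecture when one more induced subgraph is forbidden. Larger computations have since improved the bound \cite{Bab,JPILY}. In Theorem~\ref{thm:turan} we show that for every $t\ge4$, every level of the hierarchy gives a bound strictly larger than the conjectured one. The obstruction persists in the Cauchy--Schwarz calculus, and it persists if one adds the regularity condition supplied by Razborov's differential method.

The proof rests on supersaturation. A flag algebra proof that $F$-free hypergraphs have density at most $\lambda$ also shows that density $\lambda+\delta$ forces $F$ to have density $\Omega(\delta)$. This observation is simple, and we do not claim it as new. We construct regular $3$-graphs which exceed Tur\'an's density by $\delta$ and in which $K_t^3$ has density only $O(\delta^{4/3})$. Local modifications of Tur\'an's example go back to Brown, Kostochka and Frohmader \cite{Bro,Kos,Fro}, and the number of copies forced by a few extra edges is studied by Mubayi \cite{Mub}. The same principle confirms, in Theorem~\ref{thm:recursive}, the common expectation that recursive constructions are beyond the plain method (compare \cite{FV}).

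The second question has a positive answer. Pikhurko, Slia\v{c}an and Tyros \cite{PST} showed that a flag algebra certificate with suitable extra properties implies a strong form of stability. Theorem~\ref{thm:complete} goes in the opposite direction, and produces a certificate from stability. The explicit counterexample of Hatami and Norine comes from restricting an inequality to the blow-ups of one graph, where it becomes a polynomial that is not a sum of squares. We prove that for robustly stable problems with finitely many optimal weightings, all positive, this is the \emph{only} obstruction. The theorem is an analogue for hypergraph limits of Scheiderer's local--global principle for polynomials \cite{Sch03}, from which we borrow one step. We know of no earlier result that guarantees exactness of the hierarchy under a stability hypothesis.

The two theorems separate problems that look alike. The Fano plane has Tur\'an density $3/4$ \cite{dCF}. The same value is conjectured for $K_5^3$, and the complete bipartite $3$-graph attains it in both cases. The first statement has a proof by sums of squares (Corollary~\ref{cor:fano}), and the second has none.

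\section{Preliminaries}\label{sec:prel}

Fix $r\ge2$. An \emph{$r$-graph} is an $r$-uniform hypergraph. Let $L\subset\mathbb N$ be a finite set of \emph{labels}. A \emph{local function} with labels $L$ is a real function $g$ on the $r$-graphs with vertex set $L\cup S$, where $S$ is a finite set of \emph{unlabeled} vertices. Given an $r$-graph $G$ and an injection $\phi:L\to V(G)$, extend $\phi$ to a uniformly random injection of $L\cup S$, and let $p(g;G,\phi)$ be the expected value of $g$ on the induced $r$-graph. We identify local functions that have the same values $p$ in all large $r$-graphs. Equivalently, we may add unused unlabeled vertices and average over the permutations of $S$.

Two local functions are multiplied by identifying equal labels, keeping the unlabeled vertices disjoint, and multiplying the values. This gives a commutative algebra $\A_L$. We write $\A:=\A_\emptyset$. For $K\subseteq L$, the map $\av{\cdot}_K:\A_L\to\A_K$ declares the vertices of $L\setminus K$ unlabeled, and $\av{\cdot}:=\av{\cdot}_\emptyset$. For $r=2$ these are the algebras of \cite{HN}. In general $\A_L$ is the direct sum of the flag algebras of \cite{Raz07} over all types on $L$. For $g,h\in\A$ and $G$ on $n$ vertices,
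$$p(gh;G)=p(g;G)\,p(h;G)+O(1/n).$$

Let $\Sigma\subseteq\A$ be the set of finite sums of elements $\av{g^2}$, the \emph{sums of squares}. Let $\Sigma_N$ consist of the sums in which every $g$ satisfies $|L|+2|S|\le N$.

Let $\rho\in\A$ be the edge density, and let $\deg_i\in\A_{\{i\}}$ be the density of edges through the vertex labeled $i$. For an $r$-graph $F$, let $\omega=\omega^F\in\A$ be the indicator that an $r$-graph on $V(F)$ contains all the edges of $F$. Let $\J=\J(F)$ consist of the local functions that vanish on all $F$-free $r$-graphs. It is closed under unlabeling and under multiplication by arbitrary local functions. The flag algebras of $F$-free $r$-graphs are the quotients by $\J$. The \emph{level $N$ flag algebra bound} on the Tur\'an density of $F$ is
$$\theta_N(F):=\inf\{\lambda:\ \lambda-\rho\in\Sigma_N+\J\}.$$

A \emph{pattern} $B$ is a finite set $V(B)$ of colors together with a family of $r$-element multisets of colors, called edges. For a coloring $c:U\to V(B)$, the \emph{blow-up} $B[c]$ is the $r$-graph on $U$ whose edges are the $r$-sets mapped by $c$ to edges of $B$. Let $\Delta_B$ be the simplex of probability vectors on $V(B)$. For $g\in\A_L$, $c_0:L\to V(B)$ and $x\in\Delta_B$, put
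$$g_{B,c_0}(x):=\mathbb E\,g(B[c]),$$
where $c$ extends $c_0$ by coloring the unlabeled vertices independently according to $x$. This is a polynomial in $x$. The map $g\mapsto g_{B,c_0}$ is an algebra homomorphism, and unlabeling a vertex corresponds to averaging over its color. For $g\in\A$ we write $g_B$. Then $g_B(x)$ is the limit of $p(g;B[c])$ over large blow-ups whose color proportions tend to $x$.

The weighted pattern $(B,x)$ is \emph{regular} if $(\deg_1)_{B,c_0}(x)=\rho_B(x)$ for every $c_0$.

\subsection{Tur\'an's conjecture}

We use the Cauchy--Schwarz calculus in the form given in \cite{HN}, and strengthen it by the assumptions that one may make about an extremal example.

\begin{definition}\label{def:calc}
The \emph{Cauchy--Schwarz calculus} derives statements $g\ge0$ from the axioms
\begin{itemize}
\item[\bf A1:] $g^2\ge0$;
\item[\bf A2:] $\av{g^2}_K\av{h^2}_K-\av{gh}_K^2\ge0$;
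\end{itemize}
by taking non-negative linear combinations, taking products, and unlabeling. For an $r$-graph $F$ and a real number $\lambda$, the \emph{$(F,\lambda)$-calculus} has the further axioms
\begin{itemize}
\item[\bf A3:] $j\ge0$ for every $j\in\J(F)$;
\item[\bf A4:] $g\cdot(\deg_i-\rho)\ge0$ for every local function $g$ and every label $i$;
\item[\bf A5:] $\rho-\lambda\ge0$.
\end{itemize}
\end{definition}

Axiom A3 says that the hypergraph is $F$-free. Since $g$ can have either sign, A4 says that it is regular. Axiom A5 says that it is at least as dense as the conjectured optimum.

Let $r=3$, $t\ge4$ and $q:=t-1$. \emph{Tur\'an's pattern} $T_q$ has the color set $\ZZ_q$, and its edges are all multisets except $\{i,i,i\}$ and $\{i,i,i-1\}$. With uniform weights its density is $\lambda_t:=1-4/q^2$.

\begin{thm}\label{thm:turan}
Let $t\ge4$ and $F=K_t^3$.
\begin{itemize}
\item[(i)] There are regular weighted patterns of density $\lambda_t+\delta$, with $\delta>0$ arbitrarily small, in which $F$ has density $O(\delta^{4/3})$.
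\item[(ii)] The statement $\lambda_t-\rho\ge0$ is not derivable in the $(F,\lambda_t)$-calculus. Neither is $a\cdot(\lambda_t-\rho)\ge0$, for any $a\in\A$ that is positive on the uniformly weighted pattern $T_q$.
\item[(iii)] $\theta_N(F)>\lambda_t$ for every $N\ge3$.
\end{itemize}
\end{thm}

\begin{remark}
The theorem does not decide whether Tur\'an's conjecture is true. It also does not exclude multipliers that vanish on Tur\'an's construction, such as $\rho-\lambda_t$, or consequences of extremality other than A4 and A5. What it shows is that a proof by flag algebras needs some ingredient outside Definition~\ref{def:calc}.
\end{remark}

\subsection{Recursive constructions}

A $3$-graph is \emph{tightly connected} if it has no isolated vertices and any two edges are joined by a sequence of edges in which consecutive ones share two vertices. The iterated blow-up of a $3$-graph with $m$ vertices and $e$ edges has density $6e/(m^3-m)$.

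\begin{thm}\label{thm:recursive}
Let $H$ be a regular $3$-graph with $m$ vertices and $e\ge1$ edges, and let $\lambda:=6e/(m^3-m)$. If $F$ is tightly connected and has no homomorphism to $H$, then $\lambda-\rho\ge0$ is not derivable in the $(F,\lambda)$-calculus.
\end{thm}

Take for $H$ the six-vertex $3$-graph of Frankl and F\"uredi \cite{FF}, whose links are $5$-cycles. Then the theorem applies to the conjectured density $2/7$ of $K_4^-$, the tetrahedron minus an edge. Take for $H$ a single edge. Then it applies to the density $1/4$ of $C_5^-=\{123,234,345,451\}$, which is known to be correct \cite{LMP,BLLP}. So there is a true Tur\'an theorem about a five-vertex $3$-graph that cannot be derived in the calculus.

\subsection{Completeness for stable problems}

For a pattern $B$ and an $r$-graph $G$, let $\beta(G)$ be the minimum, over all colorings $c:V(G)\to V(B)$, of the fraction of $r$-sets on which $G$ and $B[c]$ differ. Following \cite{PST}, we call $f\in\A$ \emph{robustly $B$-stable} if there is $\mu>0$ such that
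\begin{equation}\label{eq:stable}
p(f;G)\ge\mu\,\beta(G)-o(1)
\end{equation}
for all $r$-graphs $G$, where $o(1)\to0$ as $|V(G)|\to\infty$.

Two distinct colors $i,j$ are \emph{twins} if, for every $(r-1)$-multiset $A$, the multisets $A+i$ and $A+j$ are both edges or both non-edges. Merging twins does not change the set of blow-ups. Let $\PP$ be the set of polynomial functions on $\Delta_B$ that are finite sums of terms $x_{i_1}\cdots x_{i_d}\,s(x)^2$, where $d\ge0$ and $s$ is a polynomial.

\begin{thm}\label{thm:complete}
Let $B$ be a pattern without twins, and let $f\in\A$ be robustly $B$-stable. Suppose that $f_B$ has finitely many zeros in $\Delta_B$, and that all their coordinates are positive. Then the following are equivalent:
\begin{itemize}
\item[(a)] $f\in\Sigma$;
\item[(b)] $f\ge0$ is derivable in the Cauchy--Schwarz calculus;
\item[(c)] $f_B\in\PP$.
\end{itemize}
These conditions hold if $|V(B)|\le3$. They also hold if the Hessian of $f_B$ on $\Delta_B$ is positive definite at every zero.
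\end{thm}

The last two sentences follow from the equivalence and from two results of Scheiderer (see also \cite[Chapter 9]{Mar}). A non-negative polynomial on a simplex belongs to $\PP$ if the simplex has dimension at most two \cite{Sch06}. It also belongs to $\PP$ if all its zeros are interior points with positive definite Hessian \cite{Sch03}.

For a Tur\'an problem one applies the theorem to $f=\lambda-\rho+C\omega$. By Lemma~\ref{lem:linear} below, an exact certificate can exist only if some such $f$ is asymptotically non-negative. Theorem~\ref{thm:complete} shows that the stable form of this necessary condition is sufficient, apart from the conditions on $f_B$. Here is an example.

\begin{cor}\label{cor:fano}
If $F$ is the Fano plane, then $\frac34-\rho+C\omega\in\Sigma$ for some $C$. Hence $\theta_N(F)=3/4$ for all large $N$.
\end{cor}

\section{Some auxiliary facts}

The set $\Sigma$ is closed under sums. It is also closed under products, since $\av{g^2}\av{h^2}=\av{(gh)^2}$ when $g$ and $h$ have disjoint sets of labels. The first lemma is standard \cite{Raz07,LS}.

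\begin{lem}\label{lem:polya}
If $g\in\A$ satisfies $p(g;G)\ge0$ for all sufficiently large $G$, then $g\in\Sigma$.
\end{lem}

\begin{proof}
For large $N$, the element $g$ is represented by the function $G\mapsto p(g;G)$ on $r$-graphs with vertex set $[N]$. Let $h$ be the square root of this function, with all vertices labeled. Then $g=\av{h^2}$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $g\in\A$, and suppose that $g\ge0$ is derivable in the $(F,\lambda)$-calculus. Then there is $C$ such that
$$g_D(y)\ge-C\,\omega_D(y)$$
for every regular weighted pattern $(D,y)$ with $\rho_D(y)\ge\lambda$. If A4 and A5 are not used, the inequality holds for all weighted patterns.
\end{lem}

\begin{proof}
Call a local function $h$ \emph{sound} if $h_{D,c_0}(y)\ge0$ for all the weighted patterns under consideration and all $c_0$. Every axiom used, other than A3, is sound, and the rules preserve soundness. Since $\J$ is closed under unlabeling and under multiplication by arbitrary local functions, induction shows that every derivable element is the sum of a sound element and some $j\in\J$.

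If $j\in\J\cap\A$ is represented on $N$ vertices, then $|j_D(y)|$ is at most $\max|j|$ times the probability that a random blow-up on $N$ vertices contains $F$. That probability is at most $N^{|V(F)|}\omega_D(y)$.
\end{proof}

The next lemma is \cite[Lemma 4.1]{HN}, with patterns in place of graphs.

\begin{lem}\label{lem:restrict}
If $g\ge0$ is derivable in the Cauchy--Schwarz calculus, then $g_{B,c_0}\in\PP$ for all $B$ and $c_0$.
\end{lem}

\begin{proof}
Axiom A1 gives a square. Axiom A2 gives an expression
$$\Big(\sum_c u_ca_c^2\Big)\Big(\sum_c u_cb_c^2\Big)-\Big(\sum_c u_ca_cb_c\Big)^2=\frac12\sum_{c,c'}u_cu_{c'}(a_cb_{c'}-a_{c'}b_c)^2,$$
in which the $u_c$ are monomials. The set $\PP$ is closed under sums and products, and unlabeling takes a sum with monomial coefficients.
\end{proof}

An \emph{automorphism} of $B$ is a permutation $\alpha$ of the colors that preserves edges and non-edges. It satisfies $B[\alpha c]=B[c]$ for every $c$.

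\begin{lem}\label{lem:unique}
Let $B$ have no twins, and let $c_0:U\to V(B)$ use every color at least $r+1$ times. If $B[c]=B[c_0]$, then $c=\alpha c_0$ for an automorphism $\alpha$.
\end{lem}

\begin{proof}
Suppose that $c(u)=c(v)$ with $u\ne v$. Then $u$ and $v$ form edges with the same $(r-1)$-subsets of $U\setminus\{u,v\}$. Under $c_0$ these subsets realize every $(r-1)$-multiset, so $c_0(u)=c_0(v)$. Thus the color classes of $c$ refine the $|V(B)|$ classes of $c_0$, and the two partitions must be equal. Hence $c=\alpha c_0$ for a permutation $\alpha$. It is an automorphism because $c_0$ realizes every $r$-multiset.
\end{proof}

\section{Proofs of Theorems~\ref{thm:turan} and~\ref{thm:recursive}}

We first describe the cliques in a blow-up of $T_q$. Suppose that a clique has $n_j$ vertices of color $j$. Then $n_j\le2$, and $n_j=2$ implies $n_{j-1}=0$. So $j\mapsto j-1$ maps the colors with $n_j=2$ injectively to the colors with $n_j=0$. It follows that the clique has at most $q$ vertices. If it has exactly $q$, then this injection is a bijection, and therefore
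\begin{equation}\label{eq:clique}
n_j=0\quad\text{implies}\quad n_{j+1}=2.
\end{equation}

In Tur\'an's example, a pair of vertices of color $i$ avoids the colors $i$ and $i-1$. By (\ref{eq:clique}) the pair could avoid the colors $i+1$ and $i+2$ instead, at no cost in density. If we then give it a few neighbors of color $i+2$, every new copy of $K_t^3$ has to use \emph{two} of them. We make this change for a small, evenly spread set of pairs.

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Fix an integer $k\ge2$. The pattern $D_k$ has the color set $\ZZ_q\times\ZZ_{k^2}$. We call its $M:=qk^2$ colors \emph{blocks}, and give them equal weights. For a block $P=(i,s)$ let
$$X(P):=\{(i+2,s+1),\ldots,(i+2,s+k)\}.$$
The edges of $D_k$ are defined as follows.
\begin{itemize}
\item Three distinct blocks form an edge if their first coordinates form an edge of $T_q$.
\item If $P=(i,s)$ and $Q=(j,s')$ are distinct, then $\{P,P,Q\}$ is an edge if $j\notin\{i+1,i+2\}$ or $Q\in X(P)$.
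\item The multiset $\{P,P,P\}$ is not an edge.
\end{itemize}
The pattern is invariant under the translations of $\ZZ_q\times\ZZ_{k^2}$, so it is regular.

(i) Compare $D_k$ with the pattern on the same blocks in which all multisets follow $T_q$. The two differ only on multisets $\{P,P,Q\}$ with $Q\ne P$. Given $P$, the number of $Q$ that give an edge is $(q-2)k^2$ for $T_q$. For $D_k$ it is $(q-2)k^2-1+k$, where we use $q\ge3$. So $D_k$ has density $\lambda_t+\delta_k$, where
$$\delta_k=\frac{3(k-1)}{M^2}=\Theta(k^{-3}).$$

Now assign independent random blocks to $t=q+1$ vertices. If the blocks are all distinct, then the vertices do not form a clique, because cliques of $T_q$ have at most $q$ vertices. The probability that at most $q-1$ distinct blocks occur is $O(M^{-2})$.

Suppose that exactly $q$ distinct blocks occur, that $P=(i,s)$ is the repeated one, and that the vertices form a clique. The first coordinates of the $q$ blocks then form a clique of $T_q$. Moreover $\{P,P,Q\}$ is an edge for each of the other blocks $Q$, so $n_{i+1}=0$. By (\ref{eq:clique}) we have $n_{i+2}=2$, and both of these blocks must lie in $X(P)$. This event has probability $O\big(M^{-1}(k/M)^2\big)$. Altogether
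$$\omega_{D_k}=O(M^{-2}+k^2M^{-3})=O(k^{-4})=O(\delta_k^{4/3}).$$

(ii) A bounded number of random blocks are distinct with probability $1-O(1/M)$. Hence the value of $a$ on $D_k$ tends to its value $a_0>0$ on $T_q$. If $a\cdot(\lambda_t-\rho)\ge0$ were derivable, Lemma~\ref{lem:linear} would give $(a_0+o(1))\delta_k=O(\delta_k^{4/3})$, which is impossible. The first assertion is the case $a=1$.

(iii) Blow-ups of $T_q$ are $F$-free, so $\theta_N(F)\ge\lambda_t$. Every element of $\Sigma_N+\J$ is derivable. By (ii), it therefore suffices to show that the infimum defining $\theta_N(F)$ is attained. We show that the image of $\Sigma_N$ in the finite-dimensional space of functions on $F$-free $N$-vertex $3$-graphs is closed.

Let $g\notin\J$ be a local function on $L\cup S$, symmetric in $S$, and choose an $F$-free $H$ on $L\cup S$ with $g(H)\ne0$. Regard $H$ as a pattern. Its blow-ups are $F$-free, since every two vertices of $F$ lie in an edge. In the homogeneous polynomial $g_{H,\mathrm{id}}(y)$, the monomial $\prod_{v\in S}y_v$ has coefficient $|S|!\,g(H)\neq0$. So $\av{g^2}_H(y)>0$ for some $y\in\Delta_H$ with positive coordinates.

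Up to renaming labels and working modulo $\J$, the functions $g$ allowed in $\Sigma_N$ fill finitely many finite-dimensional spaces. By compactness of their unit spheres, a finite sum $\Phi$ of evaluations as above satisfies $\Phi(\av{g^2})>0$ for all these $g\notin\J$. The functional $\Phi$ vanishes on $\J$. The image of $\Sigma_N$ is thus generated by a compact subset of the hyperplane $\Phi=1$, and so it is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursive}]
Let $D_k$ be the uniformly weighted pattern on $V(H)^k$ in which $\{a,b,c\}$ is an edge in two cases: if $a=b=c$, or if the entries of $a,b,c$ in the first coordinate where they are not all equal form an edge of $H$. This pattern is regular, and its density is
$$\frac{6e}{m^3}\sum_{j=0}^{k-1}m^{-2j}+m^{-2k}=\lambda+(1-\lambda)m^{-2k}.$$
Note that $\lambda<1$.

Suppose that a non-constant coloring maps every edge of $F$ to an edge of $D_k$. Consider the first coordinate in which the colors of $V(F)$ are not all equal. In this coordinate each edge of $F$ is either constant or mapped to an edge of $H$. Two edges that share two vertices are of the same kind. By tight connectivity, either the coordinate is constant on $V(F)$ or it is a homomorphism to $H$. Both are excluded.

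So only constant colorings contribute to $\omega_{D_k}$. As $F$ is not a single edge, it has at least four vertices, and $\omega_{D_k}\le m^{-3k}$. Lemma~\ref{lem:linear} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:complete}}

Clearly (a) implies (b), and (b) implies (c) by Lemma~\ref{lem:restrict}. From now on we assume (c). Let $V(B)=[m]$, and let $Z$ be the set of zeros of $f_B$ in $\Delta_B$. Put
$$\T:=\Sigma+f^2\A,\qquad \mathcal M:=\{h\in\A:\ h_B=0\text{ on }Z\}.$$
The set $\T$ is closed under sums and products. We shall see that it suffices to prove $f\in\T$, and that membership in $\T$ is a question about $r$-graphs close to the optimal blow-ups.

We use the following consequence of (\ref{eq:stable}). Consider a sequence of $r$-graphs $G$ of growing order with $p(f;G)\to0$, and take colorings that attain $\beta(G)$. Then $\beta(G)\to0$. Along a subsequence the color proportions tend to some $z$, so that $p(h;G)\to h_B(z)$ for every $h\in\A$. In particular $z\in Z$.

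\begin{lem}\label{lem:local}
If $h\in\A$ and $h_B>0$ on $Z$, then $h\in\T$.
\end{lem}

\begin{proof}
There is $K$ such that $p(h+Kf^2;G)\ge0$ for all large $G$. Otherwise we could find a sequence of growing order with $p(f;G)\to0$ and $p(h;G)\le o(1)$, which would give $h_B(z)\le0$ for some $z\in Z$. Now apply Lemma~\ref{lem:polya}.
\end{proof}

The next lemma is the step that is borrowed from the polynomial setting \cite{Sch03,Mar}.

\begin{lem}\label{lem:global}
If $f\in\T$, then $f\in\Sigma$.
\end{lem}

\begin{proof}
Write $f=s+bf^2$ with $s\in\Sigma$. For a large $K>0$ we have $K+b\in\Sigma$, and so $f+Kf^2\in\Sigma$. Let $R>0$ be an upper bound for $p(f;G)$. Choose an integer $d>2RK$, and define the polynomials
$$\gamma(y):=\Big(1-\frac y{2R}\Big)^d,\qquad \alpha(y):=\frac{1-\gamma(y)(1+Ky)}{y}.$$
Both are strictly positive on $[0,R]$. Indeed, $\gamma(y)<e^{-Ky}<1/(1+Ky)$ for $0<y\le R$, and $\alpha(0)=d/2R-K>0$. Since $p(f;G)\ge-o(1)$, Lemma~\ref{lem:polya} gives $\alpha(f),\gamma(f)\in\Sigma$. Finally,
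$$f=\alpha(f)\,f^2+\gamma(f)\,(f+Kf^2).\qedhere$$
\end{proof}

To transfer a representation of $f_B$ to $\A$, we recover the coloring of a blow-up from labeled vertices. It is important that this recovery tolerates errors.

Let $L$ be the disjoint union of $2r+3$ \emph{groups} of labels. Let $c_0:L\to[m]$ use every color exactly $r+1$ times on each group. Let $\sigma\in\A_L$ be the indicator that the labeled vertices induce $B[c_0]$, and put $\tau:=\av{\sigma}$. Then $\tau_B>0$ on $Z$, because the points of $Z$ have positive coordinates.

Let $v$ be a further vertex. A group $\Gamma$ \emph{votes} for the color $i$ if the $r$-graph on $\Gamma\cup\{v\}$ is the blow-up given by $c_0$ and $v\mapsto i$. Since $B$ has no twins, a group votes for at most one color. Let $\kappa(v)$ be the color that receives at least $r+2$ votes, and let $\kappa(v):=1$ if there is no such color. The indicator of $\kappa(v)=i$, with $v$ unlabeled, is an element $\xi_i\in\A_L$, and $\xi_1+\cdots+\xi_m=1$.

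\begin{lem}\label{lem:main}
Let $g\in\A$ be such that $g_B\in\PP$ and $g-f\in\mathcal M^2$. Then $\tau g\in\T$.
\end{lem}

\begin{proof}
Represent $g$ by a symmetric function on a non-empty set $S$ of unlabeled vertices. The local function $g(B[\kappa|_S])$ on $L\cup S$ equals $g_B(\xi)$ in $\A_L$. Hence
\begin{equation}\label{eq:split}
\tau g=\av{\sigma\,g_B(\xi)}+h,\qquad\text{where}\quad h:=\av{\sigma\cdot(g-g(B[\kappa|_S]))}.
\end{equation}
The first term lies in $\Sigma$, because $g_B\in\PP$ and
$$\av{\sigma\,\xi_{i_1}\cdots\xi_{i_d}\,s(\xi)^2}=\Big\llbracket\Big(\sigma\,s(\xi)\prod_{j=1}^d\mathbf 1[\kappa(v_j)=i_j]\Big)^2\Big\rrbracket,$$
where $v_1,\ldots,v_d$ are new labeled vertices. It remains to show that $h\in\T$.

Suppose that an $r$-graph on $L\cup S$ is a blow-up $B[c]$ and has $\sigma=1$. By Lemma~\ref{lem:unique}, $c=\alpha c_0$ on $L$ for an automorphism $\alpha$. Then $\kappa=\alpha^{-1}c$ on $S$, so the function defining $h$ vanishes. Let $u\in\A$ be the indicator that an $r$-graph on $L\cup S$ is not a blow-up of $B$. It follows that for some constant $C$,
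\begin{equation}\label{eq:hu}
|p(h;G)|\le C\,p(u;G)\qquad\text{and}\qquad p(u;G)\le C\,\beta(G).
\end{equation}

\begin{claim}\label{claim}
There is $\eta>0$ such that $p(h;G)\ge\eta\,\beta(G)$ for all large $G$ with $|p(f;G)|\le\eta$.
\end{claim}

Assume the claim, and let $K:=2C/\eta^2$. Deleting a bounded number of vertices from an $n$-vertex $G$ changes $p(f^2;G)$ by $O(1/n)$. Therefore
$$p(h+Kuf^2;G)=p(h;G)+K\,p(u;G)\big(p(f;G)^2+O(1/n)\big).$$
If $|p(f;G)|>\eta$, this is non-negative for large $n$ by the first bound in (\ref{eq:hu}). If $|p(f;G)|\le\eta$, it is at least $(\eta-O(1/n))\beta(G)$ by the claim and the second bound. So Lemma~\ref{lem:polya} gives $h+Kuf^2\in\Sigma$, and $h\in\T$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim}]
If $\beta(G)=0$, then $p(h;G)=0$ by (\ref{eq:hu}). So if the claim fails, there is a sequence of $r$-graphs $G$ with $n=|V(G)|\to\infty$, $p(f;G)\to0$, $\beta:=\beta(G)>0$ and $p(h;G)\le o(\beta)$. Let $c$ be a coloring that attains $\beta$. Then $\beta\to0$, and we may assume that the color proportions tend to some $z\in Z$. Note that $g_B(z)=0$. All asymptotic notation below refers to this sequence.

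Call an $r$-set \emph{bad} if $G$ and $B[c]$ differ on it. A random set of bounded size contains a bad set with probability $O(\beta)$. It contains two disjoint bad sets with probability $O(\beta^2)$. Put
$$\Lambda:=p(g;G)-p(g;B[c]).$$
We show that $\Lambda\ge(\mu+o(1))\beta$ and that $p(h;G)=\tau_B(z)\Lambda+o(\beta)$. Together these give a contradiction.

\medskip
\emph{Step 1: the lower bound on $\Lambda$.} Define a pattern $D$ with color set $V(G)$. A multiset with distinct elements is an edge of $D$ if it is an edge of $G$. A multiset with a repeated element is an edge of $D$ if its image under $c$ is an edge of $B$. Give $v$ the weight
$$y_v:=\frac{z_{c(v)}}{|c^{-1}(c(v))|}=\frac{1+o(1)}n,$$
so that the color class $i$ has total weight exactly $z_i$.

Let $a\in\A$ be fixed. The difference $a_D(y)-a_B(z)$ is an expectation over a bounded number of independent samples from $y$, and only samples that contain a bad set contribute to it. Those that also have a repeated vertex have total probability $O(\beta/n)$. Each sample without repetitions has $1+o(1)$ times its probability under uniform sampling without replacement. Hence
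\begin{equation}\label{eq:reweight}
a_D(y)-a_B(z)=p(a;G)-p(a;B[c])+o(\beta)=O(\beta).
\end{equation}
In particular $a_D(y)=O(\beta)$ for $a\in\mathcal M$. Since $g-f\in\mathcal M^2$, we obtain
$$\Lambda=g_D(y)+o(\beta)=f_D(y)+o(\beta).$$

Take a large blow-up $G'$ of $D$ with proportions $y$, and any coloring $c':V(G')\to[m]$. A transversal of the $n$ classes of $G'$ induces a copy of $G$, so $G'$ and $B[c']$ differ on at least $\beta\binom nr$ of its $r$-sets. Averaging over transversals shows that, as the order of $G'$ grows,
$$\liminf\beta(G')\ge r!\,(\min_v y_v)^r\,\beta\binom nr=(1+o(1))\beta.$$
Applying (\ref{eq:stable}) to these blow-ups gives $f_D(y)\ge(\mu+o(1))\beta$, as required.

\medskip
\emph{Step 2: the comparison of $p(h;G)$ with $\Lambda$.} Place $L\cup S$ in $V(G)$ by a random injection. Then $p(h;G)=E_1+E_2$, where
$$E_1:=\mathbb E\,\sigma\cdot\big(g(G[S])-g(B[c|_S])\big),\qquad E_2:=\mathbb E\,\sigma\cdot\big(g(B[c|_S])-g(B[\kappa|_S])\big).$$
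Conditionally on any placement of $S$, the probability that $\sigma=1$ is $\tau_B(z)+o(1)$. The difference in $E_1$ is non-zero with probability $O(\beta)$. So $E_1=\tau_B(z)\Lambda+o(\beta)$. It remains to prove that $E_2=o(\beta)$.

We may discard the placements of $L$ that contain two disjoint bad sets, at a cost of $O(\beta^2)$. Fix one of the remaining placements, with $\sigma=1$. Some set of at most $r$ vertices meets all bad subsets of $L$. At least $r+3$ groups avoid this set, and we call them \emph{intact}. Their union contains no bad set, so it induces both $B[c]$ and $B[c_0]$. By Lemma~\ref{lem:unique}, $c=\alpha c_0$ on this union, for an automorphism $\alpha$ that depends only on the placement of $L$.

Call $v\in S$ \emph{misread} if $\alpha\kappa(v)\ne c(v)$. If $\Gamma$ is intact and $\Gamma\cup\{v\}$ contains no bad set, then $\Gamma$ votes for $\alpha^{-1}c(v)$. So if $v$ is misread, there are at least two intact groups $\Gamma$ for which $\Gamma\cup\{v\}$ contains a bad set. Consequently one misread vertex gives a bad set, and two misread vertices give two disjoint bad sets. These events have probabilities $O(\beta)$ and $O(\beta^2)$, respectively.

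Let $c^v$ be obtained from $c|_S$ by changing the color of $v$ to $\alpha\kappa(v)$. Recall that $B[\kappa|_S]=B[\alpha\kappa|_S]$. If at most one vertex is misread, then
$$g(B[c|_S])-g(B[\kappa|_S])=\sum_{v\in S}\big(g(B[c|_S])-g(B[c^v])\big).$$
So up to an error $O(\beta^2)$, we may use the right-hand side in $E_2$. The term of $v$ vanishes unless $v$ is misread. Condition on the placement of $L$ and $v$. The colors of the other vertices of $S$ are then, up to $o(1)$, independent with distribution $z$. Regard $g_B$ as a homogeneous polynomial of degree $|S|$. The conditional expectation of the term of $v$ is
$$\frac1{|S|}\big(\partial_{c(v)}g_B(z)-\partial_{\alpha\kappa(v)}g_B(z)\big)+o(1).$$
But $g_B\ge0$ on $\Delta_B$, and $g_B$ vanishes at the interior point $z$. So all its partial derivatives at $z$ are equal, and the last expression is $o(1)$. Since $v$ is misread with probability $O(\beta)$, we conclude that $E_2=o(\beta)$.
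\end{proof}

It remains to remove the multiplier $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
If $Z$ is empty, then $f\in\T$ by Lemma~\ref{lem:local}, and Lemma~\ref{lem:global} applies. Otherwise put
$$w:=\prod_{z\in Z}\Big(1-\frac{\tau}{\tau_B(z)}\Big)\in\mathcal M.$$
We use the Krivine--Stengle Nullstellensatz \cite[Theorem 2.2.1]{Mar}. It says that if a polynomial vanishes on a set defined by finitely many non-strict polynomial inequalities, then minus some even power of it lies in the preordering generated by these inequalities. Apply it to $w_B$ and the set $Z=\{x\in\Delta_B:f_B^2=0\}$. We obtain an integer $j\ge1$, an element $s\in\PP$ and a polynomial $b$ such that
$$-2w_B^{2j}=s-bf_B^2.$$
For large $K$, the polynomial $K-b$ can be written on $\Delta_B$ as a form with non-negative coefficients, so $K-b\in\PP$. Let
$$g:=f-2w^{2j}+Kf^2.$$
Then $g_B=f_B+s+(K-b)f_B^2\in\PP$ and $g-f\in\mathcal M^2$. By Lemma~\ref{lem:main}, $\tau g\in\T$.

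Write $1-w^{2j}=a\tau$, where $a$ is a polynomial in $\tau$. Then $a_B\tau_B=1$ on $Z$, and
$$f=a\tau f+w^{2j}f=a\cdot(\tau g)+w^{2j}\,(2a\tau+f)-Ka\tau f^2.$$
The elements $a$ and $2a\tau+f$ are positive on $Z$, so they lie in $\T$ by Lemma~\ref{lem:local}. The element $w^{2j}$ is a square, and the last term is a multiple of $f^2$. Hence $f\in\T$, and $f\in\Sigma$ by Lemma~\ref{lem:global}.
\end{proof}

\section{Proof of Corollary~\ref{cor:fano}}

Let $B$ be the pattern with edges $\{1,1,2\}$ and $\{1,2,2\}$, which has no twins. Let $f:=\frac34-\rho+C\omega$. The Fano plane is not $2$-colorable, so
$$f_B=\tfrac34-3x_1x_2=\tfrac34(x_1-x_2)^2.$$
By Theorem~\ref{thm:complete}, it suffices to show that $f$ is robustly $B$-stable when $C$ is large. The counting below is of a familiar kind (compare \cite{KS,Mub}). For a large $3$-graph $G$ on $n$ vertices, we abbreviate $p(\rho;G)$ and $p(\omega;G)$ to $\rho$ and $\omega$.

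Fix $\gamma:=1/200$, and let $\varepsilon>0$ be much smaller than $\gamma^3$. We use the stability theorem for the Fano plane \cite{KS,FS}: a Fano-free $3$-graph of density $3/4-o(1)$ has a $2$-coloring with $o(n^3)$ monochromatic edges. Combined with the hypergraph removal lemma \cite{Gow,RNSSK}, it gives $\eta\in(0,\varepsilon)$ with the following property. If $\omega\le\eta$ and $\rho\ge\frac34-\eta$, then some $2$-coloring has monochromatic edges of density at most $\varepsilon$. If $\omega>\eta$ or $\rho<\frac34-\eta$, then $p(f;G)\ge\eta\ge\eta\beta(G)$, provided that $C\ge1+1/\eta$. So we may assume that neither holds.

Take a $2$-coloring with the fewest monochromatic edges, and let $x_1,x_2$ be its proportions. Let $b$ be the fraction of triples that are monochromatic edges, and let $d$ be the fraction that are bichromatic non-edges. Then
\begin{equation}\label{eq:fano}
\tfrac34-\rho=\tfrac34(x_1-x_2)^2+d-b+O(1/n).
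\end{equation}
As $b\le\varepsilon$, both $d$ and $(x_1-x_2)^2$ are $O(\varepsilon)$.

Let $b(v)$ and $d(v)$ be the corresponding fractions among the triples through $v$. Call $v$ \emph{typical} if $d(v)\le\gamma$, and \emph{heavy} if $b(v)>\gamma/6$. A vertex that is neither has $b(v)\le d(v)/6$. So the monochromatic edges through such vertices have density at most $d/2$. Hence
$$b\le d/2+3b_1+b_2,$$
where $b_1$ is the fraction of heavy vertices, and $b_2$ is the density of monochromatic edges whose vertices are all typical.

Let $v$ be heavy. By the choice of the coloring, each color class contains at least a $\gamma/6$ fraction of all pairs as edges of the link of $v$. Map a point of the Fano plane to $v$. Complete the three lines through this point by three such pairs, not all from the same class. Each of the other four lines meets all three pairs, so it is bichromatic. A random extension is therefore a copy of the Fano plane with probability at least $(\gamma/6)^3-4d-o(1)$. This gives $b_1=O(\omega)$.

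Next map a line of the Fano plane to a monochromatic edge whose vertices are typical. With probability at least $1/17$, the other four points land in the other color class. Each of the other six lines then consists of one typical vertex and two vertices of the opposite color. So we obtain a copy with probability at least $1/17-6\gamma-o(1)>0$. This gives $b_2=O(\omega)$.

Thus $b-d/2\le C_1\omega$ for a constant $C_1$. If $C\ge2C_1$, then $C\omega$ is at least $b-d/2$ and at least $2b-d$. By (\ref{eq:fano}), $p(f;G)\ge\max(d/2,\,b)-O(1/n)$. Since $\beta(G)\le b+d$, we get
$$p(f;G)\ge\tfrac13\beta(G)-O(1/n).$$
This proves robust stability, and so $f\in\Sigma$. Finally, $\omega\in\J$ gives $\theta_N(F)\le3/4$ for large $N$, and the blow-ups of $B$ give the reverse inequality. \qed

\end{document}
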